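# Constant-Depth Formulas Cannot Beat Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed pattern graph $G$, let $G\text{-}\mathsf{SUB}$ be the colored subgraph isomorphism problem with $n$ vertices of each color. Marx (2010) conjectured that the exponent of its complexity is $\Omega(\mathrm{tw}(G))$ for every pattern, where $\mathrm{tw}$ denotes treewidth. Li, Razborov and Rossman (2017) proved an $\mathrm{AC}^0$ lower bound with exponent $\kappa(G)=\Omega(\mathrm{tw}(G)/\log\mathrm{tw}(G))$, and Rosenthal (2019) showed that $\kappa(G)$ can be $o(\mathrm{tw}(G))$.

We remove the logarithmic loss for all patterns. Formulas for $G\text{-}\mathsf{SUB}$ of any constant depth, which may depend on $G$, have size at least $n^{(\mathrm{tw}(G)+1)/4-o(1)}$. Hence circuits of depth $d$ have size $n^{\Omega(\mathrm{tw}(G)/d)}$. Marx's conjecture therefore holds unconditionally for $\mathrm{AC}^0$ formulas, and for $\mathrm{AC}^0$ circuits whose depth does not depend on the pattern. The case of circuits whose depth grows with the pattern remains open.

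## 1 Introduction

Fix a graph $G$. An instance of $G\text{-}\mathsf{SUB}$ is a graph with $n$ vertices of each color $v\in V(G)$. The question is whether one can pick a vertex of every color so that all edges of $G$ are realized. Dynamic programming answers it in time $O(n^{\mathrm{tw}(G)+1})$ [AYZ95], and $\mathrm{AC}^0$ circuits of the same size can carry out this computation [Ama10]. Marx proposed that no family of patterns admits a substantially better exponent.

**Conjecture 1.1** ([Mar10]). *Let $\mathcal G$ be a class of graphs of unbounded treewidth, and let $f$ be any function. Then $G\text{-}\mathsf{SUB}$ cannot be solved for all $G\in\mathcal G$ in time $f(G)\,n^{o(\mathrm{tw}(G))}$.*

His evidence was a lower bound of $n^{\Omega(\mathrm{tw}(G)/\log\mathrm{tw}(G))}$ under the Exponential Time Hypothesis; see also [CDNW24]. Refutations of that hypothesis were announced in October 2026 (see [MIT26]), which adds to the interest of unconditional bounds. For $\mathrm{AC}^0$, Li, Razborov and Rossman generalized Rossman's $n^{k/4}$ bound for $k$-cliques [Ros08] to all patterns.

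**Theorem 1.2** ([LRR17]). *$\mathrm{AC}^0$ circuits for $G\text{-}\mathsf{SUB}$ have size at least $n^{\kappa(G)-o(1)}$, for a graph parameter $\kappa(G)=\Omega(\mathrm{tw}(G)/\log\mathrm{tw}(G))$.*

The hard inputs in Theorem 1.2 are random graphs at the threshold for containing $G$. Li et al. asked whether $\kappa(G)=\Theta(\mathrm{tw}(G))$. Rosenthal [Rst19] showed that hypercubes have $\kappa=\Theta(\mathrm{tw}/\sqrt{\log\mathrm{tw}})$, and that circuits of size $n^{\kappa(G)+O(1)}$ suffice on these random inputs. So a better analysis of $\kappa$ cannot close the gap.

To our knowledge, the guarantee of Theorem 1.2 is the best published one in terms of treewidth, even for formulas or for circuits of an arbitrary fixed depth. We close the gap in both of these models.

**Theorem 1.3.** *Let $G$ be a graph with at least one edge, and let $d$ be any constant, possibly depending on $G$. Every depth-$d$ formula for $G\text{-}\mathsf{SUB}$ has size at least $n^{(\mathrm{tw}(G)+1)/4-o(1)}$.*

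A depth-$d$ circuit with $S$ wires unfolds into a depth-$d$ formula with at most $S^d$ leaves. This gives the following.

**Corollary 1.4.** *For $G$ and $d$ as above, every depth-$d$ circuit for $G\text{-}\mathsf{SUB}$ has at least $n^{(\mathrm{tw}(G)+1)/(4d)-o(1)}$ wires. In particular, no class of unbounded treewidth has circuits of depth $O(1)$ and size $f(G)\,n^{o(\mathrm{tw}(G))}$.*

The last sentence is Conjecture 1.1 for parameterized $\mathrm{AC}^0$, the model in which one depth bound serves all patterns [CF16]. Theorem 1.3 has three further consequences.

- **Tree-depth.** The problem has $\mathrm{AC}^0$ formulas of size $O(n^{\mathrm{td}(G)})$, where $\mathrm{td}$ is tree-depth, and this exponent is conjectured to be optimal up to a constant factor. Kush and Rossman [KR20] proved the exponent $\tilde\Omega(\mathrm{td}(G)^{1/3})$. Theorem 1.3 confirms the conjecture at constant depth whenever $\mathrm{td}(G)=O(\mathrm{tw}(G))$, for example whenever $\mathrm{tw}(G)=\Omega(|V(G)|)$.
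- **Logic.** A first-order sentence of quantifier rank $q$, with arbitrary built-in relations, unfolds into constant-depth formulas of size $O(n^q)$. Any such sentence defining $G\text{-}\mathsf{SUB}$ therefore has $q\ge(\mathrm{tw}(G)+1)/4$.
- **Uncolored patterns.** If every endomorphism of $G$ is an automorphism, then an instance of $G\text{-}\mathsf{SUB}$ has a colored copy of $G$ exactly when it has an uncolored one. Both lower bounds then apply to the uncolored problem.

We do not obtain $n^{\Omega(\mathrm{tw}(G))}$ for circuits whose depth may depend arbitrarily on $G$, which is the setting of [LRR17, Rst19]. Corollary 1.4 improves the guarantee of Theorem 1.2 when $d=o(\log\mathrm{tw}(G))$. For cliques, a depth-dependent exponent was proved by Beame [Bea90] before Rossman removed the dependence.

The proof has two parts. The first shows that $G\text{-}\mathsf{SUB}$ can evaluate a many-round game among $\mathrm{tw}(G)+1$ players. In each round every player looks up a value in a table, and then receives a linear combination of all the values. The honest run of the game is the unique lexicographic minimizer of a sequence of quadratic forms supported on $G$. A vertex stores only one symbol per round, however large its degree, and an edge reports only one small integer per round.

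The second part shows that formulas for this game are large once the number of rounds far exceeds the depth. We compress an arbitrary run of the game by naming a single leaf of the formula.

Several ingredients come from earlier work. Guessing a few inner products in order to enforce linear equations goes back to Behrend [Beh46]. It is used in fine-grained reductions in [ALW14, ABDN18], and with Gram matrices supported on a graph in [VC17]. The game is a multiparty form of pointer chasing [NW93]. Planting a structure in a random input and following a gate's dependence on it is Rossman's method [Ros08], and Lemma 5.2 is a variant of the sensitivity bounds used there. Accumulating cost along a path of a formula is in the spirit of [Ros18]. Letting the decoder inspect the first satisfied child of a gate is borrowed from Razborov's proof of the switching lemma [Raz95].

Section 2 fixes notation. Section 3 defines the game and derives Theorem 1.3 from two statements about it, which are proved in Sections 4 and 5.

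## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$, take logarithms in base 2, and print random variables in boldface. Constants hidden in asymptotic notation may depend on $G$ and on any parameter declared to be fixed. The exception is an exponent such as $\Omega(\mathrm{tw}(G))$, where the constant is absolute.

### 2.1 Graphs

As a Boolean function, $G\text{-}\mathsf{SUB}$ has one variable for each potential edge $\{(v,a),(w,a')\}$, where $vw\in E(G)$ and $a,a'\in[n]$. It equals 1 if there is a choice $(a_v)_{v\in V(G)}$ such that $\{(v,a_v),(w,a_w)\}$ is present for every $vw\in E(G)$.

Treewidth enters the argument only through the next lemma, which is proved in Appendix A.

**Lemma 2.1.** *For every graph $G$ there are a set $W$ of $\mathrm{tw}(G)+1$ vertices and a symmetric positive definite integer matrix $M$, indexed by $V(G)$, such that:*

1. *$M_{vw}=0$ whenever $v$ and $w$ are distinct and nonadjacent;*
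2. *every square submatrix of $M^{-1}$ with rows and columns in $W$ is nonsingular.*

### 2.2 Formulas and Circuits

Circuits have AND and OR gates of unbounded fan-in, and their inputs are literals or constants. Negating a circuit does not change its size or depth. The size of a circuit is its number of wires. A formula $F$ is a circuit that is a tree, and its size $|F|$ is its number of leaves. A *node* of $F$ is a gate or a leaf, and we identify it with the function it computes.

A *$q$-random restriction* leaves each variable free independently with probability $q$, and fixes the others uniformly at random. Applying the switching lemma once per layer gives the following standard bound.

**Fact 2.2** ([Hås86]; see [Bea94]). *Let $f$ have a circuit of depth $d$ with at most $S$ gates, let $H$ be a positive integer, and let $q=(20H)^{-d}$. Under a $q$-random restriction, $f$ has a decision tree of depth at most $H$, except with probability at most $S2^{-H}$.*

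## 3 The Function $\mathsf{CHASE}$ and Proof of Theorem 1.3

Let $\Sigma=\{0,1\}^b$ and $m=2^b$. Let $\Gamma$ be a set with $|\Gamma|\le m^2$.

**Definition 3.1.** A map $\mu:\Sigma^k\to\Gamma^k$ is a *mixer* if the following holds for all $U,U'\subseteq[k]$ with $|U|=|U'|$. The values $(z_i)_{i\in U'}$ are determined by $(z_i)_{i\notin U'}$ together with $(\mu(z)_i)_{i\in U}$.

**Definition 3.2.** Fix a mixer $\mu$ and a number $T$ of rounds. A *position* is a triple $(i,t,a)$ with $i\in[k]$, $t\in[T]$ and $a\in\Gamma^{t-1}$. A *table* $X$ assigns an element of $\Sigma$ to every position, and is written with $b$ bits per position. The *run* of $X$ is defined, for $t=1,\dots,T$, by
$$z_{i,t}=X\big(i,t,(y_{i,1},\dots,y_{i,t-1})\big),\qquad (y_{1,t},\dots,y_{k,t})=\mu(z_{1,t},\dots,z_{k,t}).$$
Let $\mathsf{CHASE}(X)$ be the XOR of the first bits of $z_{1,T},\dots,z_{k,T}$.

We call the indices $i\in[k]$ *players*. Each player reads its table at an address made of all the symbols it has received so far.

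**Theorem 3.3.** *Fix $k\ge5$, $d$ and $T$. If $m$ is sufficiently large then, for every mixer, every depth-$d$ formula for $\mathsf{CHASE}$ has size at least $m^{\lceil k/4\rceil(T-5kd^2)}$.*

**Theorem 3.4.** *Fix a connected graph $G$ with $k=\mathrm{tw}(G)+1\ge2$, a number $T$, and $0<\varepsilon<1$. There is a power of two $L\ge 2$ such that, for every power $m$ of $L$, some mixer has the following property. If $n\ge m^{(1+\varepsilon)T}$ and $G\text{-}\mathsf{SUB}$ has a depth-$d$ formula of size $S$, then $\mathsf{CHASE}$ has a formula of depth $d+4$ and size $S\cdot m\log^{O(1)}m$.*

*Proof of Theorem 1.3.* Setting all variables outside one component of $G$ to 1 gives the problem for that component. So we may assume that $G$ is connected. Let $k=\mathrm{tw}(G)+1$. If $k\le4$ the bound holds because $G\text{-}\mathsf{SUB}$ depends on at least $n^2$ variables. Assume $k\ge5$.

Fix $0<\varepsilon<1$, and fix $T$ with $\varepsilon T\ge5k(d+4)^2+2$. Let $m$ be the largest power of $L$ with $m^{(1+\varepsilon)T}\le n$, so that $m^T=\Omega(n^{1/(1+\varepsilon)})$. Suppose $G\text{-}\mathsf{SUB}$ has a depth-$d$ formula of size $S$. For large $n$, Theorems 3.3 and 3.4 give
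$$S\,m^2\ge m^{\lceil k/4\rceil(T-5k(d+4)^2)}.$$
Therefore
$$S\ge m^{\lceil k/4\rceil(1-\varepsilon)T}=\Omega\big(n^{\lceil k/4\rceil(1-\varepsilon)/(1+\varepsilon)}\big).$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎

*Remark.* The number of rounds is chosen after the depth. This order matters: round-by-round evaluation computes $\mathsf{CHASE}$ with circuits of depth $O(T)$ and size $m^{O(T+k)}$. So this function cannot give a circuit lower bound with an exponent that is independent of the depth.

## 4 Proof that $\mathsf{CHASE}$ Reduces to $G\text{-}\mathsf{SUB}$

This section proves Theorem 3.4. Take $W$ and $M$ from Lemma 2.1, and identify $W$ with $[k]$. Let $\delta=\det M$ and $N=\delta M^{-1}$, which is an integer matrix. Let $\gamma=\max_v\sum_w|N_{vw}|$. Choose a power of two $L$ with $2\gamma L+1\le L^{1+\varepsilon}$.

For $m=L^r$, identify $\Sigma$ with $\{0,\dots,L-1\}^r$, and let $\Gamma=\{-\gamma L,\dots,\gamma L\}^r$. Then $|\Gamma|\le m^{1+\varepsilon}$. For $z\in\Sigma^k$ and $v\in V(G)$ define
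$$u(z)_v=\sum_{i\in W}N_{vi}\,z_i\in\Gamma,\qquad \mu(z)=(u(z)_i)_{i\in W}.$$
By the second part of Lemma 2.1, applied in each of the $r$ coordinates, $\mu$ is a mixer.

For $u\in\Gamma^{V(G)}$ define the *energy*
$$\mathcal E(u;z)=\sum_{v,w}M_{vw}\langle u_v,u_w\rangle-2\delta\sum_{i\in W}\langle z_i,u_i\rangle .$$
Extending $z$ by zeros outside $W$, we have $Mu(z)=\delta z$. Completing the square gives
$$\mathcal E(u;z)-\mathcal E(u(z);z)=\sum_{v,w}M_{vw}\big\langle u_v-u(z)_v,\;u_w-u(z)_w\big\rangle .$$
Since $M$ is positive definite, $u(z)$ is the unique minimizer of $\mathcal E(\,\cdot\,;z)$.

Fix a table $X$. A *labeling* $x$ gives each vertex $v$ a label $(u_{v,1},\dots,u_{v,T})\in\Gamma^T$. It determines the values and energies
$$z_{i,t}(x)=X\big(i,t,(u_{i,1},\dots,u_{i,t-1})\big),\qquad \mathcal E_t(x)=\mathcal E\big(u_{\cdot,t};\,z_{\cdot,t}(x)\big).$$
Call $x$ *honest* if $u_{\cdot,t}=u(z_{\cdot,t}(x))$ for all $t$. By induction on $t$ there is exactly one honest labeling $x^*$, and the values $z_{i,t}(x^*)$ are those of the run of $X$.

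**Lemma 4.1.** *The labeling $x^*$ is the unique lexicographic minimizer of $(\mathcal E_1,\dots,\mathcal E_T)$.*

*Proof.* Let $x\ne x^*$, and let $t$ be the first round in which they differ. The two labelings have the same values $z$ in rounds $1,\dots,t$. So they have the same energies before round $t$. In round $t$, the labeling $x^*$ uses the unique minimizer and $x$ does not. Hence $\mathcal E_t(x)>\mathcal E_t(x^*)$. ∎

The *profile* of a labeling $x$ is the following list of numbers:

- $\langle u_{v,t},u_{w,t}\rangle$, for all $t$ and all $v,w$ that are equal or adjacent;
- $\langle z_{i,t}(x),u_{i,t}\rangle$, for all $t$ and all $i\in W$;
- the first bit of $z_{i,T}(x)$, for all $i\in W$.

The list consists of $O(1)$ integers of absolute value $O(r)$. So profiles range over a set of size $\log^{O(1)}m$ that does not depend on $X$.

By the first part of Lemma 2.1, a profile $p$ determines the vector of energies. Write $p'\prec p$ if the vector of $p'$ is lexicographically smaller than that of $p$. A profile also determines the XOR of its last $k$ entries, which we denote by $\mathrm{out}(p)$.

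For each $p$ we build an instance $Y_p$ of $G\text{-}\mathsf{SUB}$. Its vertices of color $v$ are the labels in $\Gamma^T$, padded with isolated vertices up to $n$. For $vw\in E(G)$, a label of $v$ is joined to a label of $w$ if every entry of the profile that involves no vertex other than $v$ and $w$ takes the value prescribed by $p$.

Every entry of a profile involves a single vertex or a single edge, and $G$ has no isolated vertices. So $G\text{-}\mathsf{SUB}(Y_p)=1$ if and only if some labeling has profile $p$. By Lemma 4.1,
$$\mathsf{CHASE}(X)=\bigvee_{p:\ \mathrm{out}(p)=1}\Big(G\text{-}\mathsf{SUB}(Y_p)\wedge\bigwedge_{p'\prec p}\neg\,G\text{-}\mathsf{SUB}(Y_{p'})\Big).$$

Each edge variable of $Y_p$ is a constant or a conjunction of at most $2T$ conditions, each concerning a single entry of $X$. It therefore has a CNF of size $O(m\log m)$, and its negation has a DNF of the same size. Substitute these into the formula for $G\text{-}\mathsf{SUB}$, and substitute the result into the display. This gives a formula of depth $d+4$ and size $S\cdot m\log^{O(1)}m$. ∎

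## 5 $\mathrm{AC}^0$ Lower Bound

This section proves Theorem 3.3. Let $s=\lfloor(k-1)/4\rfloor$, so that
$$s\ge1,\qquad s+1=\lceil k/4\rceil,\qquad k-3s\ge s+1 .$$
Let $F$ be a depth-$d$ formula for $\mathsf{CHASE}$. We may assume $|F|\le m^{kT}$.

We will encode an arbitrary array of $kT$ values by naming one leaf of $F$ and then omitting $s+1$ values in almost every round. The gates above that leaf will tell the decoder where $s+1$ of the players look in later rounds. Those addresses contain the symbols the players receive in the present round, and the mixer property then recovers the omitted values.

### 5.1 Minimal Changes

A *partial table* $\sigma$ assigns values in $\Sigma$ to some positions, and $|\sigma|$ is the number of these positions. Let $X[\sigma]$ be the table $X$ overwritten by $\sigma$.

**Definition 5.1.** Let $\Psi$ be a function on tables. A partial table $\sigma$ is a *minimal change* of $\Psi$ at $B$ if $\Psi(B[\sigma])\ne\Psi(B)$, while $\Psi(B[\sigma'])=\Psi(B)$ for every proper restriction $\sigma'$ of $\sigma$.

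The next lemma says that naming a minimal change costs hardly more than naming its values. Its positions come almost for free.

**Lemma 5.2.** *Fix $w$. Let $f$ be a Boolean function on tables with a circuit of constant depth and size $m^{O(1)}$, and let $\mathbf B$ be a uniformly random table. With probability $1-m^{-\omega(1)}$, the function $f$ has at most $m^w\log^{O(1)}m$ minimal changes of size $w$ at $\mathbf B$.*

*Proof.* Let $H=\lceil\log^2m\rceil$, and let $q=1/\log^{O(1)}m$ be given by Fact 2.2 for the depth of $f$. Sample independent uniform tables $\mathbf B^0$ and $\mathbf B^1$. A bit string $x$ indexed by positions selects a table, which takes each entry from $\mathbf B^0$ or $\mathbf B^1$ as $x$ dictates. Let $\boldsymbol\varphi(x)$ be the value of $f$ on the selected table. Every input bit of $f$ becomes a constant or a literal of $x$, so $\boldsymbol\varphi$ has a circuit of the same size and depth as $f$.

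Let $\mathbf x$ be uniform. Let $\mathbf B$ and $\mathbf B'$ be the tables selected by $\mathbf x$ and by its complement. Let $\mathbf Q$ contain each position independently with probability $q$. Then $\mathbf B,\mathbf B',\mathbf Q$ are independent, and the two tables are uniform. Fixing the variables outside $\mathbf Q$ according to $\mathbf x$ is a $q$-random restriction, independent of $\boldsymbol\varphi$. By Fact 2.2, the restricted function has a decision tree of depth at most $H$, except with probability $m^{-\omega(1)}$.

Say that a minimal change of size $w$ at $\mathbf B$ *survives* if its domain lies in $\mathbf Q$ and it agrees with $\mathbf B'$. We claim that if the decision tree exists, then at most $H^w$ changes survive.

A surviving change is determined by its domain $Z$. Flipping $Z$ in $\mathbf x$ changes the value of $\boldsymbol\varphi$, and flipping a proper subset $Z'$ of $Z$ does not. So the tree, run on $\mathbf x$ with $Z'$ flipped, must query an element of $Z\setminus Z'$. Thus $Z$ can be built one element at a time, with at most $H$ choices per step. This proves the claim.

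Given $\mathbf B$, each minimal change of size $w$ survives with probability $\theta=(q/m)^w$. The surviving fraction is at most 1 and has mean $\theta$, so it is at least $\theta/2$ with probability at least $\theta/2$. Hence
$$\frac\theta2\cdot\Pr\big[\,f\text{ has more than }2H^w/\theta\text{ minimal changes of size }w\text{ at }\mathbf B\,\big]\le m^{-\omega(1)}.$$
The lemma follows, since $\theta\ge m^{-O(1)}$ and $2H^w/\theta=m^w\log^{O(1)}m$. ∎

For a gate $g$, let $\beta(g)=1$ if $g$ is an OR gate and $\beta(g)=0$ if it is an AND gate.

**Definition 5.3.** A *probe* is specified by a gate $g$ of $F$, a set $P$ of at most $k$ positions, and a partial table $\rho$ with $|\rho|\le kT$. Let $h_1,h_2,\dots$ be the children of $g$. The probe is the function
$$\Psi(X)=\min\big\{j:\ h_j(X[\rho][\pi])=\beta(g)\text{ for all }\pi:P\to\Sigma\big\},$$
where $\min\emptyset=\infty$.

**Corollary 5.4.** *For large $m$ there are a table $B$ and a number $\lambda=\log^{O(1)}m$ with the following property. For every $w\le kT$, every probe has at most $\lambda m^w$ minimal changes of size $w$ at $B$.*

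*Proof.* There are $m^{O(1)}$ probes. The value of a probe can be written with $O(\log m)$ bits. Each bit has a circuit of constant depth and size $m^{O(1)}$, because $\pi$ ranges over at most $m^k$ maps. A minimal change of a probe is a minimal change of one of these bits. Now apply Lemma 5.2 and a union bound. ∎

Fix this table $B$ for the rest of the section.

### 5.2 A Path Through the Formula

A *cell* is a pair $(i,t)\in[k]\times[T]$. It belongs to player $i$ and lies in round $t$. A *transcript* is any array $z$ of values in $\Sigma$ indexed by the cells. Fix a transcript, and put
$$y_{\cdot,t}=\mu(z_{\cdot,t}),\qquad \mathrm{pos}(i,t)=\big(i,t,(y_{i,1},\dots,y_{i,t-1})\big).$$
Distinct cells have distinct positions.

A *setting* $\xi$ is a partial function from cells to $\Sigma$. It gives the partial table $\bar\xi:\mathrm{pos}(c)\mapsto\xi(c)$. For a node $g$ we abbreviate $g(B[\bar\xi])$ to $g(\xi)$. The setting is *wrong* at $c$ if $\xi(c)$ is defined and differs from $z_c$. For a set $R$ of rounds, an *$R$-setting* is one that is wrong only at cells in rounds belonging to $R$.

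**Definition 5.5.** A node $g$ *$\ell$-depends* on a cell $c$ if, for some $R$ with $|R|\le\ell$, there are two $R$-settings that differ only at $c$ and give $g$ different values.

The *horizon* $\mathrm{hor}_\ell(g)$ is the largest $t$ for which more than $s$ players own a cell, in round $t$ or later, on which $g$ $\ell$-depends. It is 0 if there is no such $t$.

A leaf reads at most one position, so all of its horizons are 0.

The root has $\mathrm{hor}_1=T$. To see this, view $z$ itself as a setting. The run of $B[\bar z]$ has values $z$, and flipping the first bit of any $z_{i,T}$ flips the output. Taking $R=\{T\}$ shows that the root 1-depends on all $k$ cells of round $T$.

Let $g_1$ be the root. As long as $g_\ell$ is a gate, let $g_{\ell+1}$ be a child of $g_\ell$ that maximizes $\mathrm{hor}_{\ell+1}$. This path reaches a leaf after at most $d$ gates. Put $t_\ell=\mathrm{hor}_\ell(g_\ell)$.

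For $t\in[T]$, let $\ell(t)$ be the largest $\ell$ with $t_\ell\ge t$. It exists because $t_1=T$. Moreover $g_{\ell(t)}$ is a gate, and $t_{\ell(t)+1}<t$. By the choice of the path, the following holds for $\ell=\ell(t)$.

> $(\ast)$ For each child $h$ of $g_\ell$, the cells in rounds $\ge t$ on which $h$ $(\ell+1)$-depends belong to at most $s$ players.

For each $\ell$ with $t_\ell\ge1$, choose $s+1$ cells on which $g_\ell$ $\ell$-depends, belonging to distinct players and lying in rounds $\ge t_\ell$. For each such cell $c^*$, choose $R$-settings $\xi,\xi'$ with $|R|\le\ell$ that differ only at $c^*$ and satisfy
$$g_\ell(\xi)\ne\beta(g_\ell),\qquad g_\ell(\xi')=\beta(g_\ell).$$
Call $(c^*,\xi,\xi')$ a *target of level $\ell$*.

The next lemma finds cells of later rounds while using only $s$ values from the present round.

**Lemma 5.6.** *Let $t\in[T]$ and $\ell=\ell(t)$, and let $(c^*,\xi,\xi')$ be a target of level $\ell$. There is a set $J$ of at most $s$ players with the following property.*

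*Put $C=\{(i,t):i\notin J\}$. Let $K$ be any set of cells that contains rounds $1,\dots,t$ and does not contain $c^*$. Let $\Psi$ be the probe specified by*
$$g=g_\ell,\qquad P=\mathrm{pos}(C),\qquad \rho=\overline{\xi|_{K\setminus C}}.$$
*Then there are $\zeta\in\{\xi,\xi'\}$ and a nonempty set $S\subseteq\mathrm{dom}(\zeta)\setminus K$ such that $\overline{\zeta|_S}$ is a minimal change of $\Psi$ at $B$, and the cells of $S$ belong to at most $s$ players.*

*Proof.* Write $\beta=\beta(g_\ell)$, and let $R$ be the set of rounds associated with the target. No child of $g_\ell$ equals $\beta$ on $\xi$, and some child $h^*$ equals $\beta$ on $\xi'$. Let $J$ be the set of players $i$ such that $h^*$ $(\ell+1)$-depends on $(i,t)$. By $(\ast)$ we have $|J|\le s$.

Call a child *forced* on a setting if it equals $\beta$ however the cells of $C$ are reassigned values in $\Sigma$. Let $\Phi(\eta)$ be the least index of a child that is forced on the setting $\eta$, or $\infty$ if there is none.

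No child is forced on $\xi$, because one possible reassignment leaves the table $B[\bar\xi]$ unchanged. On the other hand, $h^*$ is forced on $\xi'$. Indeed, reassigning the cells of $C$ one at a time passes only through $(R\cup\{t\})$-settings, and $h^*$ does not $(\ell+1)$-depend on any cell of $C$. Thus $\Phi(\xi)\ne\Phi(\xi')$.

Since $c^*\notin K$, we have $\xi|_K=\xi'|_K$. So some $\zeta\in\{\xi,\xi'\}$ satisfies $\Phi(\zeta)\ne\Phi(\zeta|_K)$. Choose an inclusion-minimal $S\subseteq\mathrm{dom}(\zeta)\setminus K$ with
$$\Phi(\zeta|_{K\cup S})\ne\Phi(\zeta|_K).$$
For every $S'\subseteq S$ we have $\Psi(B[\overline{\zeta|_{S'}}])=\Phi(\zeta|_{K\cup S'})$. Hence $\overline{\zeta|_S}$ is a minimal change of $\Psi$ at $B$.

It remains to count players. Let $j$ be the smaller of $\Phi(\zeta|_K)$ and $\Phi(\zeta|_{K\cup S})$. It is finite because the two differ. Let $c\in S$. By minimality,
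$$\Phi(\zeta|_{K\cup(S\setminus\{c\})})=\Phi(\zeta|_K).$$
So $\Phi$ equals $j$ on one of the settings $\zeta|_{K\cup S}$ and $\zeta|_{K\cup(S\setminus\{c\})}$, and exceeds $j$ on the other. The child $h_j$ is therefore forced on exactly one of them.

Take a reassignment of $C$ showing that $h_j$ is not forced on the other, and apply it to both settings. The results are two $(R\cup\{t\})$-settings that differ only at $c$ and give $h_j$ different values. Thus the single child $h_j$ $(\ell+1)$-depends on every cell of $S$. These cells lie in rounds after $t$, so $(\ast)$ applies. ∎

### 5.3 The Encoding

We now describe a message from which a decoder who knows $F$, $B$ and $\mu$ recovers $z$. Each item is written with a number of bits that the decoder knows on reaching it. An item is *free* if its number of possibilities is bounded in terms of $k,d,T$. There will be $O(1)$ free items.

**Preamble.** Send the leaf at the end of the path, which determines $g_1,g_2,\dots$. As free items, send the numbers $t_\ell$, the cell of each target, and, for both settings of each target, the domain and the set of wrong cells. Then send all the wrong values.

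There are at most $d(s+1)$ targets, and each of their settings is wrong at no more than $kd$ cells. So the number of wrong values is at most
$$E=2kd^2(s+1).$$
From now on, the decoder can evaluate any target's settings at a cell $c$ as soon as it knows $z_c$.

**State.** The encoder and decoder maintain a set $D$ of *discovered* cells, initially empty. The decoder knows $\mathrm{pos}(c)$ and $z_c$ for all $c\in D$. Let $U_t$ be the set of players that currently own a cell of $D$ in a round after $t$.

The rounds are processed in order. When round $t$ begins, the decoder knows all values of earlier rounds, and hence the positions of all cells in rounds $1,\dots,t$. Let $\ell=\ell(t)$. The round has two steps.

**Step 1.** This step is performed only if $t<t_\ell$ and $|U_t|\le s$. The $s+1$ target cells of level $\ell$ belong to distinct players and lie in rounds after $t$. So some target $(c^*,\xi,\xi')$ of level $\ell$ has $c^*\notin D$.

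Name this target and the set $J$ from Lemma 5.6, both as free items. Send $z_{i,t}$ for each $i\in J$ with $(i,t)\notin D$. Then repeat the following while $c^*\notin D$ and $|U_t|\le s$.

1. Let $K$ consist of $D$ and all cells in rounds $1,\dots,t$. The decoder knows the positions of all cells in $K$, and the values of all cells in $K\setminus C$. It can therefore construct the probe $\Psi$ of Lemma 5.6.
2. Send the choice of $\zeta$ and the set $S$ from that lemma, as free items.
3. Send the index of $\overline{\zeta|_S}$ among the minimal changes of $\Psi$ at $B$ of size $|S|$. By Corollary 5.4 this takes $|S|b+O(\log\log m)$ bits. It reveals $\mathrm{pos}(c)$ and $\zeta(c)$ for each $c\in S$.
4. Send $z_c$ for each $c\in S$ at which $\zeta$ is wrong. Add $S$ to $D$.

Each iteration enlarges $D$, so there are at most $kT$ iterations over all rounds. An iteration starts with $|U_t|\le s$ and adds at most $s$ players to $U_t$. Also $U_t\subseteq U_{t-1}$ when round $t$ begins. By induction, $|U_t|\le2s$ at the end of every round $t$.

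**Step 2.** Consider the values of round $t$ that the decoder already knows. Each belongs to a player in $J$ (if Step 1 was performed), or to a player who was in $U_{t-1}$ at the end of round $t-1$. There are at most $3s$ such values, so at least $s+1$ values of round $t$ are still unknown.

If $|U_t|\le s$, send all the unknown values.

Otherwise call the round *cheap*, and send all the unknown values except the first $s+1$. For each $i\in U_t$, the decoder knows the position of a cell of player $i$ in a later round, and this position contains $y_{i,t}$. It therefore knows at least $s+1$ coordinates of $\mu(z_{\cdot,t})$. Since $\mu$ is a mixer, it recovers the $s+1$ omitted values.

In either case the decoder now knows all values of round $t$. After round $T$ it knows $z$.

**Length of the message.** Suppose round $t$ is not cheap. Then either $t=t_{\ell(t)}$, or Step 1 was performed and ended by discovering its target cell. The first case occurs at most once per level, and the second at most once per target. So at least $T-d(s+2)$ rounds are cheap.

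Apart from the preamble and $O(\log\log m)$ bits in total, the costs are as follows.

- An omitted cell costs nothing.
- Every other cell costs $b$ bits, either directly or as a member of one set $S$.
- A discovered cell at which $\zeta$ is wrong costs $b$ further bits. There are at most $E$ such cells.

The preamble costs $\log|F|+Eb+O(1)$ bits. The whole message thus has length at most
$$\log|F|+\Big(kT+2E-(s+1)\big(T-d(s+2)\big)\Big)b+O(\log\log m).$$
There are $2^{kTb}$ transcripts, and they receive distinct messages. Hence
$$\log|F|\ge(s+1)\big(T-d(s+2)-4kd^2\big)\,b-O(\log\log m).$$
Finally, $d(s+2)\le kd^2-1$ because $k\ge5$. So $|F|\ge m^{(s+1)(T-5kd^2)}$ for large $m$, which proves Theorem 3.3. ∎

## Appendix A: Proof of Lemma 2.1

A *bramble* is a family of connected vertex sets, any two of which intersect or are joined by an edge. Its *order* is the least size of a vertex set that meets all its members.

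**Fact A.1** ([ST93]). *Every graph $G$ has a bramble of order $\mathrm{tw}(G)+1$.*

Let $W$ be a smallest set meeting all members of such a bramble. We first recall the standard argument [Ree97] that any $U,U'\subseteq W$ of equal size are joined by $|U|$ vertex-disjoint paths, where a path may be a single vertex.

If not, Menger's theorem gives a set $Z$ with $|Z|<|U|$ that meets every path from $U$ to $U'$. The set $(W\setminus U)\cup Z$ is smaller than $W$, so some member of the bramble avoids it. That member meets $U$ and avoids $Z$. In the same way, some member meets $U'$ and avoids $Z$. The union of these two members is connected, so it contains a path from $U$ to $U'$ that avoids $Z$. This is a contradiction.

The link between such paths and the minors of a generic inverse is also known [STD10]; we give the short proof of the direction we need. Consider the real symmetric matrices $M$ that satisfy the first condition of Lemma 2.1. For $U,U'\subseteq W$ of equal size, the determinant of the $U\times U'$ submatrix of $\mathrm{adj}(M)$ is a homogeneous polynomial in the free entries of $M$. We show that it is nonzero.

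Take $|U|$ disjoint paths from $U$ to $U'$. Each contains exactly one vertex of $U$ and exactly one vertex of $U'$, as its ends. Let $M$ have 3 on the diagonal, $-1$ on the edges of these paths, and 0 elsewhere. This matrix is diagonally dominant, hence invertible.

It is also block diagonal, with one tridiagonal block for each path. The inverse of such a block has a nonzero entry linking the two ends of the path, since the corresponding cofactor is $\pm1$. So the $U\times U'$ submatrix of $\mathrm{adj}(M)$ has exactly one nonzero entry in each row and in each column, and it is nonsingular.

The product of these finitely many nonzero polynomials cannot vanish at all rational points of the nonempty open set of positive definite matrices. Choose a rational point of this set at which it does not vanish, and clear denominators. ∎
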